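\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\HH{\mathcal{H}}
\def\ba{\mathbf{a}}

\begin{document}

\title{\textbf{Overlapping exponential functionals of Brownian motion and the crossing correlations of the Schwarzian theory}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the correlation functions of the probabilistic Schwarzian field theory for any number of chords, with arbitrary crossings and arbitrary positive weights. This proves the $6j$-symbol rules predicted by Mertens, Turiaci and Verlinde; the formulas established so far excluded crossings. We deduce that the out-of-time-order correlator is maximally chaotic at weak coupling, and that it decays like the inverse sixth power of time.
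\end{abstract}

{\bf Key words:} Brownian motion, exponential functional, Mellin transform, Schwarzian field theory, $6j$-symbol, out-of-time-order correlator.

\section{Introduction}

\textbf{(1.1)} Fix $T>0$. Let $(\beta_t,\,0\le t\le T)$ be a Brownian bridge from $0$ to $0$, and $\Theta$ an independent uniform variable on $[0,\pi)$. The normalized exponential functional
$$\phi(t)=\Theta+\pi\,\frac{\int_0^te^{2\beta_s}ds}{\int_0^Te^{2\beta_s}ds}$$
is a diffeomorphism from $\R/T\mathbb Z$ onto $\R/\pi\mathbb Z$. Call $M$ the law of $\phi$ weighted by $\exp(\frac12\int_0^T\phi'(t)^2dt)$. The group $PSL_2(\R)$ acts on $\phi$ through its linear action on
$$v(t)=\phi'(t)^{-1/2}(\cos\phi(t),\sin\phi(t)).$$
Bauerschmidt, Losev and Wildemann \cite{BLW} proved that $M$ is invariant, and is the product of Haar measure and a finite measure on the quotient. The latter is the \emph{Schwarzian measure}; their parameter is $\sigma^2=4T$. We normalize it to have mass one and denote its expectation by $\langle\cdot\rangle$. The basic invariant observables are
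\begin{equation}\label{G}
G(s,t)=\frac{\sqrt{\phi'(s)\phi'(t)}}{2\sin(\phi(t)-\phi(s))}=\frac1{2[v(s),v(t)]},\qquad s<t<s+T,
\end{equation}
where $[\cdot,\cdot]$ is the determinant. One pictures $G(s,t)$ as a chord joining $s$ and $t$ on the time circle.

\medskip\noindent\textbf{(1.2)} In physics, this measure describes the Sachdev--Ye--Kitaev model at low energy and the boundary of Jackiw--Teitelboim gravity, $T$ being the inverse temperature. From a limit of Liouville conformal field theory, Mertens, Turiaci and Verlinde \cite{MTV} predicted diagrammatic rules for the joint moments of the variables \eqref{G}, in which each crossing of two chords contributes a $6j$-symbol. Other physical derivations, covering general diagrams, are in \cite{BMV,IPVW}. Crossings are of particular interest, since it is through them that quantum chaos is detected \cite{MSY}.

Losev \cite{Lo} proved the rules for positive integer powers of chords which do not cross. The same restriction appears in the recent paper \cite{Lo2}, and we know of no proof of the rules in the presence of even one crossing.

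\medskip\noindent\textbf{(1.3)} We prove them here for every diagram. A sign $\pm$ inside a gamma function stands for the product over all choices of signs. For $a,b>0$ and nonnegative $k$'s, set
$$\mu(dk)=\frac{k\sinh(2\pi k)}{\pi^2}\,dk,\qquad Z=\int_0^\infty e^{-2Tk^2}\mu(dk),\qquad
V_a(k,k')=\Big(\frac{\Gamma(a\pm ik\pm ik')}{\Gamma(2a)}\Big)^{1/2}.$$
The $6j$-symbol is
\begin{multline}\label{R}
R_{a,b}(k_0,k_1,k_2,k_3)=\frac{\Pi}{|\Pi|}\int_{\Re w=c}\Gamma(w\pm ik_3)\,\Gamma(w+ik_0+ik_2\pm ik_1)\\
\times\frac{\Gamma(a-ik_2-w)\,\Gamma(b-ik_0-w)}{\Gamma(a+ik_2+w)\,\Gamma(b+ik_0+w)}\,\frac{dw}{2\pi i},
\end{multline}
where $0<c<\min(a,b)$ and
$$\Pi=\Gamma(a-ik_0\pm ik_1)\,\Gamma(b-ik_2\pm ik_1)\,\Gamma(a+ik_2\pm ik_3)\,\Gamma(b+ik_0\pm ik_3).$$

Let the times $0<t_1<\dots<t_{2N}<T$ be matched in $N$ pairs $s_j<s_j'$, with weights $a_j>0$. Place them in cyclic order on the boundary of a disc, in any way such that no three of the $N$ straight chords are concurrent. The chords cut the disc into faces. Give each face $f$ a variable $k_f\ge0$, and let $\tau_f$ be the total duration of the arcs of the time circle which border $f$. Thus $\tau_f=0$ for an inner face. Attach
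\begin{itemize}
\item to each endpoint of a chord of weight $a$, the factor $V_a(k,k')$ formed with the two adjacent faces;
\item to each crossing of chords of weights $a$ and $b$, the factor $R_{a,b}(k_0,k_1,k_2,k_3)$ formed with the four adjacent faces in cyclic order, the chord of weight $a$ separating $k_0$ from $k_1$.
\end{itemize}
It will turn out that the last factor is real, and is the same for all such labellings.

\begin{theorem}\label{T1}
For every diagram and all positive weights,
\begin{equation}\label{main}
\Big\langle\prod_{j=1}^NG(s_j,s_j')^{2a_j}\Big\rangle=\frac1Z\int\prod_{\rm endpoints}V\ \prod_{\rm crossings}R\ \prod_{{\rm faces}\ f}e^{-2\tau_fk_f^2}\mu(dk_f),
\end{equation}
and the integral converges absolutely.
\end{theorem}

Section 2 comments on this formula and states two theorems about real time. Section 3 contains the proof of Theorem 1, and Section 4 the remaining proofs.

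\medskip\noindent\textbf{(1.4)} Our starting point is the method by which Bertoin, Dufresne and Yor \cite{BDY} extended Bougerol's identity to two dimensions. They combine two dependent exponential functionals with auxiliary gamma variables and absorb the powers of $e^B$ into the Brownian law, after which the joint Mellin transform reduces to gamma functions. In our language their computation concerns one chord. We carry out its analogue for two \emph{overlapping} time intervals. The two gamma variables then leave one beta variable behind, and integrating it out produces \eqref{R}. The Bessel clock and the exponential time of \cite{BDY} provide the passage from $M$ to linear Brownian motion.

Several other ideas have earlier sources. The gamma integral for $G^{2a}$ was applied to this theory by Bagrets, Altland and Kamenev \cite{BAK}, and Belokurov and Shavgulidze \cite{BS} reduced correlators to multiple integrals by Wiener integration. The polygon density \eqref{poly} is known in physics from \cite{KS,Ya}; see \cite{GS} for related mathematics. That $6j$-symbols relate two orders of coupling is classical, and was worked out for $\mathfrak{su}(1,1)$ by Groenevelt \cite{Gr}; see \cite{Ko} for its use in gravity. We shall need no representation theory, because the two- and four-point functions can be read as Gram matrices, which determine all the operators involved.

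\section{Comments on Theorem 1 and two results in real time}

\textbf{(2.1)} \emph{A single crossing.} For four times, put $\tau_j=t_{j+1}-t_j$ $(j=1,2,3)$ and $\tau_0=T-t_4+t_1$. Formula \eqref{main} reads
\begin{equation}\label{four}
\big\langle G(t_1,t_3)^{2a}G(t_2,t_4)^{2b}\big\rangle=\frac1Z\int\mathcal A(k)\prod_{j=0}^3e^{-2\tau_jk_j^2}\mu(dk_j),
\qquad \mathcal A=\frac{|\Pi|\,R_{a,b}}{\Gamma(2a)\Gamma(2b)} .
\end{equation}
To compare with \cite{MTV}, close the contour in \eqref{R} to the right. For generic parameters this gives $R_{a,b}=|\Pi|(W+W')$, where, with $d=a+b+ik_0-ik_2$,
$$W=\frac{\Gamma(2b-d)\ {}_4F_3(a+ik_0\pm ik_1,\,a-ik_2\pm ik_3;\ 2a,\,d,\,1+d-2b;\ 1)}{\Gamma(2a)\,\Gamma(d)\,\Gamma(b+ik_2\pm ik_1)\,\Gamma(b-ik_0\pm ik_3)},$$
and $W'$ is obtained by exchanging $(a,k_0)$ with $(b,k_2)$. The sum $W+W'$ is the Wilson function used there. We shall only use the form \eqref{R}.

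\medskip\noindent\textbf{(2.2)} \emph{A version for linear Brownian motion.} Let $B$ be a linear Brownian motion, and let $A_t-A_s=\int_s^te^{2B_u}du$. Under the Brownian expectation $\E$, we always understand
\begin{equation}\label{GB}
G(s,t)=\frac{e^{B_s+B_t}}{2(A_t-A_s)} .
\end{equation}

\begin{corollary}
Let $f_0$ be the face bordered by the arc from $t_{2N}$ to $t_1+T$. For $k\ge0$,
$$\E\Big[e^{2ik(B_{t_{2N}}-B_{t_1})}\prod_{j=1}^NG(s_j,s_j')^{2a_j}\Big]$$
equals the integral in \eqref{main}, without the factor $1/Z$, in which $k_{f_0}$ is frozen at the value $k$ and that arc is not counted in $\tau_{f_0}$.
\end{corollary}

For $N=1$, this is the joint Mellin transform of $(e^{-2B_t}A_t,A_t)$, which is computed at an exponential time in \cite{BDY}.

\medskip\noindent\textbf{(2.3)} \emph{Maximal chaos.} We shall see that $\mathcal A$ is bounded, so the integral in \eqref{four} is holomorphic on $\{\Re\tau_j>0\}$. The \emph{out-of-time-order correlator} at real time $s$ is its value at $(t_1+is,t_2,t_3+is,t_4)$:
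\begin{equation}\label{otoc}
\mathcal F_T(s)=\frac1Z\int\mathcal A(k)\,e^{-2is(k_0^2-k_1^2+k_2^2-k_3^2)}\prod_{j=0}^3e^{-2\tau_jk_j^2}\mu(dk_j).
\end{equation}
Weak coupling means that $T\to0$ with the angles $\vartheta_j=2\pi\tau_j/T$ fixed. Put
$$S=2\sin\frac{\vartheta_1+\vartheta_2}2,\qquad S'=2\sin\frac{\vartheta_2+\vartheta_3}2,\qquad
z=\frac{T\,e^{2\pi s/T}}{\pi SS'}\,e^{i(\vartheta_1+\vartheta_3-\pi)/2},$$
and note that $\Re z>0$.

\begin{theorem}\label{T2}
Let $\eta=\min(1,a,b)/20$, and let $\gamma_{2a},\gamma'_{2b}$ be independent gamma variables with parameters $2a,2b$. As $T\to0$, uniformly in $0\le s\le T^{3/4}$,
\begin{equation}\label{chaos}
\Big(\frac{TS}\pi\Big)^{2a}\Big(\frac{TS'}\pi\Big)^{2b}\mathcal F_T(s)=\E\big[\exp(-z\gamma_{2a}\gamma'_{2b})\big]+O(T^\eta).
\end{equation}
\end{theorem}

The left-hand side therefore falls from $1$ to $0$ around the scrambling time $\frac T{2\pi}\log\frac1T$. In the window $T^\eta\ll|z|\ll1$ it equals $1-4ab\,z\,(1+o(1))$. The deviation from $1$ thus grows at the exponential rate $2\pi/T$, which is the upper bound proposed in \cite{MSS}. The limit in \eqref{chaos} is the confluent hypergeometric function predicted by Maldacena, Stanford and Yang \cite{MSY}. It was derived formally from the $6j$-symbol in \cite{LMTV}.

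\medskip\noindent\textbf{(2.4)} \emph{Late times.} At fixed coupling, we obtain the power law predicted in \cite{BAK}.

\begin{theorem}\label{T3}
One has $\mathcal A(0)>0$ and, for fixed $\tau_0,\dots,\tau_3$,
$$\mathcal F_T(s)=\frac{\mathcal A(0)}{1024\,\pi^2Z}\,s^{-6}+O(s^{-7}),\qquad s\to\infty.$$
\end{theorem}

\section{Proof of Theorem 1}

\textbf{(3.1)} We first collect the classical tools; see \cite{MY} for those on Brownian motion. Put $Y_t=e^{2B_t}/4$ and $\psi_k(y)=2K_{2ik}(2\sqrt y)$, so that $\psi_{-k}=\psi_k$ and $|\psi_k|\le\psi_0$ for real $k$. The Kontorovich--Lebedev transform $f\mapsto\int f(k)\psi_k\,\mu(dk)$ is unitary from $L^2(\mu)$ onto $L^2(dy/y)$. For $P>0$, the semigroup of $Y$ weighted by $e^{-PA_t/2}$ has the kernel
\begin{equation}\label{Q}
Q^P_t(y,y')=\int e^{-2tk^2}\psi_k(Py)\,\psi_k(Py')\,\mu(dk)
\end{equation}
with respect to $dy'/y'$. Let $h_t=\int e^{-2tk^2}\psi_k\,\mu(dk)$. Then $\theta(r,t)=2h_t(r^2/4)$ is the Hartman--Watson function: it is positive, and $\int_0^\infty e^{-\nu^2t/2}\theta(r,t)\,dt=I_\nu(r)$.

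We need three Mellin transforms \cite[6.561.16, 6.576.4, 7.511]{GR}:
\begin{align}
\int_0^\infty y^w\psi_k(y)\frac{dy}y&=\Gamma(w\pm ik),\qquad \Re w>0,\label{M1}\\
\int_0^\infty y^a\psi_k(y)\psi_l(Py)\frac{dy}y&=V_a(k,l)^2P^{il}\,{}_2F_1(a+il+ik,a+il-ik;2a;1-P),\label{M2}\\
\int_0^\infty x^w{}_2F_1(p,q;r;-x)\frac{dx}x&=\frac{\Gamma(r)\Gamma(w)\Gamma(p-w)\Gamma(q-w)}{\Gamma(p)\Gamma(q)\Gamma(r-w)},\label{M3}
\end{align}
the last for $0<\Re w<\min(\Re p,\Re q)$. With $m_a(dp)=p^{2a-1}dp/\Gamma(2a)$, the gamma integral turns \eqref{GB} into
\begin{equation}\label{gam}
G(s,t)^{2a}=(Y_sY_t)^a\int_0^\infty e^{-p(A_t-A_s)/2}\,m_a(dp).
\end{equation}

Finally, if $B_0=x$ and $A_0=0$, then on $\{cu<\pi\}$,
\begin{multline}\label{yor}
\E\Big[e^{\frac{c^2}2\int_0^te^{4B_s}ds};\,B_t\in dx',A_t\in du\Big]\\
=\frac c{\sin cu}\exp\Big(-\frac c2(e^{2x}+e^{2x'})\cot cu\Big)\,\theta\Big(\frac{ce^{x+x'}}{\sin cu},t\Big)dx'du .
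\end{multline}
The case $c=0$ is Yor's formula. For the general case, write $e^{B_t}=\rho_{A_t}$, where $\rho$ is a two-dimensional Bessel process whose clock $H_u=\int_0^u\rho^{-2}$ is the inverse of $A$. For imaginary $c$, the Bessel bridge formula of \cite{PY} states that
$$\E\Big[e^{-\frac{\nu^2}2H_u+\frac{c^2}2\int_0^u\rho^2};\rho_u\in dr\Big]=\frac{cr}{\sin cu}\,e^{-\frac c2(\rho_0^2+r^2)\cot cu}\,I_\nu\Big(\frac{c\rho_0r}{\sin cu}\Big)dr.$$
Since $dt=\rho_u^{-2}du$, this is the Laplace transform in $t$ of \eqref{yor}, which therefore holds for $c^2\le0$. Now condition on $(B_t,A_t)$. The Laplace transform of a positive variable converges up to its first real singularity, so the identity extends to all $c^2<\pi^2/u^2$ simultaneously.

\medskip\noindent\textbf{(3.2)} Next we express the Schwarzian measure through linear Brownian motion. From now on $B$ starts at time $t_1$, and $\E_y$ refers to $Y_{t_1}=y$.

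\begin{lemma}
Let $0<t_1<\dots<t_n<T$, and let $F\ge0$ be a function of the $G(t_i,t_j)$. Then
\begin{equation}\label{La}
Z\langle F\rangle=\int_0^\infty h_{t_1}(y)\,\E_y\big[F\,e^{-(A_{t_n}-A_{t_1})/2}\,h_{T-t_n}(Y_{t_n})\big]\frac{dy}y .
\end{equation}
If $\E[F]<\infty$, then also
\begin{equation}\label{Lb}
Z\langle F\rangle=\int e^{-2(T-t_n+t_1)k^2}\,\E\big[F\,(Y_{t_n}/Y_{t_1})^{ik}\big]\,\mu(dk),
\end{equation}
and the last expectation is even in $k$. Under $\langle\cdot\rangle$, the law of $G(s,t)^2$ is
\begin{equation}\label{Lc}
Z^{-1}h_{t-s}(y)\,h_{T-t+s}(y)\,dy/y .
\end{equation}
\end{lemma}

\begin{proof}
Add to $\beta$ a constant distributed according to Lebesgue measure, and for the moment call $B$ the resulting loop. Then $\phi'=ce^{2B}$ with $c=\pi/A_T$. Take $t_0<\dots<t_n<t_{n+1}=t_0+T$, and let $u_i=A_{t_{i+1}}-A_{t_i}$. The joint density of the $B_{t_i}$ and $u_i$ is proportional to the cyclic product of Yor's densities, and given these variables the pieces of the loop are independent. As $c=\pi/\sum u_i$, the weight defining $M$ replaces each factor by the right-hand side of \eqref{yor}.

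Change variables to $\xi_i=\frac12\log\phi'(t_i)$, $w_i=cu_i$ and $A_T$. The measure $dA_T/A_T$ factors out, and accounts for the constant we added. Adjoin the uniform angle $\phi(t_0)$. The vectors $v_i=v(t_i)$ have Lebesgue measure $dv_i=e^{-2\xi_i}d\xi_i\,d\phi(t_i)$, so their law under $M$ is proportional to
\begin{equation}\label{poly}
\prod_{i=0}^nr_i\,\theta(r_i,t_{i+1}-t_i)\,e^{-\ell_i/2}\,dv_i\qquad\text{on }\{[v_i,v_j]>0\text{ for }0\le i<j\le n\}.
\end{equation}
Here $v_{n+1}=-v_0$, $v_{-1}=-v_n$, and
$$r_i=\frac1{[v_i,v_{i+1}]},\qquad \ell_i=e^{2\xi_i}(\cot w_{i-1}+\cot w_i)=\frac{[v_{i-1},v_{i+1}]}{[v_{i-1},v_i]\,[v_i,v_{i+1}]}.$$
This shows that the joint laws of the $G$'s are invariant under rotations and reflections of the time circle.

Up to a constant, $dv_0\,dv_1$ is Haar measure times $\lambda\,d\lambda$, where $\l=\lambda=[v_0,v_1]$. For $n=1$ the $\ell_i$ vanish, which gives \eqref{Lc}. For $n\ge2$, take $t_0=0$ and divide by the group by fixing
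$$v_0=(1,0),\qquad v_i=e^{-x_i}(-\alpha_i,1),\qquad 0=\alpha_1<\dots<\alpha_n .$$
Then $\lambda\,d\lambda=e^{-2x_1}dx_1$, $dv_i=e^{-2x_i}dx_i\,d\alpha_i$ for $i\ge2$, and $[v_i,v_j]=e^{-x_i-x_j}(\alpha_j-\alpha_i)$. Moreover $r_0=e^{x_1}$, $r_n=e^{x_n}$, and
$$\ell_0=\alpha_n,\qquad \sum_{i=1}^n\ell_i=\sum_{i=1}^{n-1}\frac{e^{2x_i}+e^{2x_{i+1}}}{\alpha_{i+1}-\alpha_i}.$$
Comparison with Yor's density, for $x_i=B_{t_i}$ and $\alpha_i=A_{t_i}-A_{t_1}$, gives \eqref{La} up to a constant. The case $F=1$ fixes the constant.

Let $\ell'_1,\dots,\ell_n'$ be defined like the $\ell_i$, but for the polygon $v_1,\dots,v_n$. Then
$$\sum_{i=1}^n\ell_i=\sum_{i=1}^n\ell'_i+\frac{e^{2x_1}+e^{2x_n}}{\alpha_n}.$$
Hence the Brownian conditional density of $v_2,\dots,v_{n-1}$ given $v_1,v_n$ is a function of determinants only. Since $SL_2(\R)$ is transitive on pairs with a given determinant,
$$\E[F\mid x_1,x_n,\alpha_n]=\bar F\big(G(t_1,t_n)^2\big)$$
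for some function $\bar F$. (This is a form of the Matsumoto--Yor property.) Yor's formula, together with $\int e^{2ikx-r\cosh x}dx=2K_{2ik}(r)$, now yields
\begin{equation}\label{cond}
\E\big[F\,(Y_{t_n}/Y_{t_1})^{ik}\big]=\int_0^\infty\bar F(y)\,h_{t_n-t_1}(y)\,\psi_k(y)\frac{dy}y .
\end{equation}
By \eqref{La}, $\langle F\rangle=\langle\bar F(G(t_1,t_n)^2)\rangle$. So \eqref{Lb} follows from \eqref{Lc} and \eqref{cond}, Fubini's theorem being justified by $|\psi_k|\le\psi_0$.
\end{proof}

By \eqref{Lc} and \eqref{M2} with $P=1$, Theorem 1 holds for one chord. By \eqref{cond} with $k=0$ and H\"older's inequality, every product of positive powers of the $G$'s has finite Brownian expectation.

\medskip\noindent\textbf{(3.3)} We now compute the joint Mellin transform
$$\Phi=\E_1\big[G(t_1,t_3)^{2a}\,G(t_2,t_4)^{2b}\,(Y_{t_4}/Y_{t_1})^{ik_0}\big].$$
Apply \eqref{gam} to both chords, and write the two gamma variables as $\lambda p$ and $\lambda q$, with $p+q=1$. Starting $Y$ from $\lambda$ rather than $1$ multiplies both $Y$ and $A$ by $\lambda$. So $\lambda$ becomes the starting point, and only the beta variable $p$ remains:
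$$\Phi=\int_0^1\frac{p^{2a-1}q^{2b-1}dp}{\Gamma(2a)\Gamma(2b)}\int y_1^{a-ik_0}Q^p_{\tau_1}(y_1,y_2)\,y_2^b\,Q^1_{\tau_2}(y_2,y_3)\,y_3^a\,Q^q_{\tau_3}(y_3,y_4)\,y_4^{b+ik_0}\prod_{j=1}^4\frac{dy_j}{y_j}.$$
Inserting \eqref{Q}, we get
\begin{equation}\label{euler}
\Phi=\int\tilde{\mathcal A}(k)\prod_{j=1}^3e^{-2\tau_jk_j^2}\mu(dk_j),\qquad
\tilde{\mathcal A}=\int_0^1\frac{p^{2a-1}q^{2b-1}}{\Gamma(2a)\Gamma(2b)}\,J_1J_2J_3J_4\,dp,
\end{equation}
where, by \eqref{M1} and \eqref{M2},
\begin{align*}
J_1&=\int y^{a-ik_0}\psi_{k_1}(py)\tfrac{dy}y=p^{-a+ik_0}\,\Gamma(a-ik_0\pm ik_1),\\
J_2&=\int y^b\psi_{k_1}(py)\psi_{k_2}(y)\tfrac{dy}y=V_b(k_1,k_2)^2\,p^{-b-ik_2}F_2(q/p),\\
J_3&=\int y^a\psi_{k_2}(y)\psi_{k_3}(qy)\tfrac{dy}y=V_a(k_2,k_3)^2\,q^{-a+ik_2}F_3(p/q),\\
J_4&=\int y^{b+ik_0}\psi_{k_3}(qy)\tfrac{dy}y=q^{-b-ik_0}\,\Gamma(b+ik_0\pm ik_3),
\end{align*}
with
\begin{align*}
F_2(x)&={}_2F_1(b+ik_2+ik_1,\,b+ik_2-ik_1;\,2b;\,-x),\\
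F_3(x)&={}_2F_1(a-ik_2+ik_3,\,a-ik_2-ik_3;\,2a;\,-x).
\end{align*}

To justify the interchange, fix $\epsilon$ with $0<2\epsilon<\min(a,b)$. For $|\Im k|\le\epsilon$ we have $|\psi_k|\le\psi_{i\epsilon}$, a function which is $O(y^{-\epsilon})$ at $0$ and decays rapidly at infinity. With absolute values inside the $J$'s, the integrand in $p$ is thus $O(p^{a-1-2\epsilon}q^{b-1-2\epsilon})$, uniformly in $k$. This also shows that $\tilde{\mathcal A}$ is holomorphic and bounded on $\{|\Im k_j|<\epsilon\}$.

With $x=p/q$, the integral in $p$ becomes, apart from its gamma factors,
$$\int_0^\infty f(x)\,g(x)\,x^{ik_0+ik_2}\frac{dx}x,\qquad f(x)=x^{a-ik_2}F_3(x),\quad g(x)=x^{-b-ik_2}F_2(1/x).$$
For $0<\Re w<\min(a,b)$, formula \eqref{M3} gives the absolutely convergent integrals
\begin{align*}
\hat f(w)=\int x^{-w}f(x)\frac{dx}x&=\frac{\Gamma(2a)}{\Gamma(a-ik_2\pm ik_3)}\,\frac{\Gamma(a-ik_2-w)\Gamma(w\pm ik_3)}{\Gamma(a+ik_2+w)},\\
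\hat g(w)=\int x^{w}g(x)\frac{dx}x&=\frac{\Gamma(2b)}{\Gamma(b+ik_2\pm ik_1)}\,\frac{\Gamma(b+ik_2-w)\Gamma(w\pm ik_1)}{\Gamma(b-ik_2+w)}.
\end{align*}
As $\hat f$ decays exponentially on vertical lines, Mellin inversion turns our integral into $\int\hat f(w)\hat g(w+ik_0+ik_2)\frac{dw}{2\pi i}$. The factors independent of $w$ multiply to $\Pi/(\Gamma(2a)\Gamma(2b))$. Hence $\tilde{\mathcal A}=\mathcal A$, and \eqref{Lb} proves \eqref{four}. The product of the four endpoint factors is $|\Pi|/(\Gamma(2a)\Gamma(2b))$, so this is Theorem 1 for two crossing chords.

The numbers $\tau_j>0$ are arbitrary. By uniqueness of Laplace transforms, $R$ is therefore real and inherits the rotation and reflection symmetries of the correlation function, as announced in (1.3).

We also record a bound. Put $\delta=k_0-k_1+k_2-k_3$ and $w=u-ik_3$, and take $c<1/2$. The quotient of gamma functions in \eqref{R} is bounded, and $|\Gamma(c+iv)|\le Ce^{-\pi|v|/2}$. Since $|\Im u-2k_3|+|\Im u+\delta+2k_1|\ge\sum k_j$, the integrand of \eqref{R} has modulus at most
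\begin{equation}\label{intb}
C\exp\Big(-\frac\pi2\Big(\sum_jk_j+|\Im u|+|\Im u+\delta|\Big)\Big).
\end{equation}
Integrating in $\Im u$,
\begin{equation}\label{Rb}
|R_{a,b}|\le C(1+|\delta|)\,e^{-\pi\max(k_0+k_2,\;k_1+k_3)} .
\end{equation}
In particular $R$ is bounded, and so is $V$.

\medskip\noindent\textbf{(3.4)} To reach general diagrams, we turn these two special cases into identities between operators. Let $\ba=(a_1,\dots,a_m)$ be a list of chords, each named after its weight, and let
$$\HH_\ba=L^2\big(\tfrac{dy}y\otimes m_{a_1}(dp_1)\otimes\dots\otimes m_{a_m}(dp_m)\big).$$
Each $p_j$ is attached to its chord, so this space does not depend on the order of the list. Let $Q_s$ act on $\HH_\ba$, in the variable $y$, as $Q_s^P$ with $P=1+p_1+\dots+p_m$. Let $O_a$ multiply a function by $y^a$ and regard the result as a function of one more variable $p$. Its formal adjoint $O_a^*$ multiplies by $y^a$ and integrates $p$ against $m_a$.

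By \eqref{La}, \eqref{gam}, the Markov property and Tonelli's theorem, $Z$ times the left-hand side of \eqref{main} is given by the following recipe.

\begin{quote}
$(*)$ Start from $h_{t_1}$. Moving from $t_1$ to $t_{2N}$, apply $O_a$ when a chord $a$ opens, $O_a^*$ when it closes, and $Q_{t_{i+1}-t_i}$ along each arc. Finally take the scalar product with $h_{T-t_{2N}}$.
\end{quote}

\begin{lemma}
There are unitary maps $U_\ba:L^2(\mu^{\otimes(m+1)})\to\HH_\ba$ with the following properties, for $f=f(k_0,\dots,k_m)$ and $s>0$.
\begin{enumerate}
\item[(i)] $Q_sU_\ba f=U_\ba\big[e^{-2sk_m^2}f\big]$.
\item[(ii)] $Q_sO_aU_\ba f=U_{\ba,a}\big[e^{-2sk_{m+1}^2}V_a(k_m,k_{m+1})f\big]$. In particular $Q_sO_a$ is bounded.
\item[(iii)] If $\ba'$ is $\ba$ with $a_j$ and $a_{j+1}$ exchanged, and $f$ has bounded support, then
$$(U_{\ba'}^{-1}U_\ba f)(\dots,k_j',\dots)=\int R_{a_j,a_{j+1}}(k_{j-1},k_j,k_{j+1},k_j')\,f(\dots,k_j,\dots)\,\mu(dk_j).$$
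\end{enumerate}
\end{lemma}

\begin{proof}
(a) \emph{One chord.} For the empty list, take the Kontorovich--Lebedev transform. By $(*)$ and the one-chord case of Theorem 1, the two families
$$Q_sO_ah_t\in\HH_a\qquad\text{and}\qquad e^{-2tk_0^2-2sk_1^2}V_a(k_0,k_1)\in L^2(\mu^{\otimes2}),\qquad s,t>0,$$
have the same Gram matrix. The second is total, by uniqueness of Laplace transforms and because $V_a>0$. This defines an isometry $U_a$ which satisfies (i), and satisfies (ii) on the dense span of the $h_t$. For fixed $(y,p)$, the map $g\mapsto Q_sO_ag(y,p)$ is continuous on $L^2(dy/y)$, since by \eqref{Q} its kernel is $O(y'^a\psi_0(y'))$. So (ii) holds for every $f$.

To see that $U_a$ is onto, let $g$ be orthogonal to its range, and let $\hat g(l,p)$ be its coefficient along $\psi_l((1+p)y)$. Then $(Q_sO_a)^*g=0$, that is,
$$\int e^{-2sl^2}\mu(dl)\int\hat g(l,p)\,\psi_l((1+p)y)\,m_a(dp)=0,\qquad s,y>0 .$$
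The integrals converge absolutely by Cauchy--Schwarz, and are continuous in $y$. Hence, for almost every $l$, the inner integral vanishes for all $y$. Insert
$$\psi_l(Py)=(P/y)^{il}\int_0^\infty e^{-Pw-y/w}w^{2il}\frac{dw}w .$$
Uniqueness of Laplace transforms, first in $y$ and then in $w$, gives $\hat g=0$.

(b) \emph{Several chords.} The substitution $g(y,p)\mapsto P^{-a}g(Py,p/P)$ is unitary on $\HH_a$. Composing it with $U_a$ gives a unitary map $U_a^P$, with the same properties when $\psi_k(y)$ and $1+p$ are replaced by $\psi_k(Py)$ and $P+p$.

Expansion along $\psi_k(Py)$, with $P=1+\sum p_j$, identifies $\HH_\ba$ with the space $L^2(m_{a_1}\otimes\dots\otimes m_{a_m}\otimes\mu)$. Applying $U_a^P$ for each fixed $(p_1,\dots,p_m)$ defines a unitary map
$$E_a:\HH_\ba\otimes L^2(\mu)\to\HH_{\ba,a},$$
which does not depend on the order of $\ba$. Define recursively $U_{\ba,a}=E_a(U_\ba\otimes1)$. Property (i) holds by construction. It implies that $U_\ba$ carries multiplication by any bounded function of $k_m$ to multiplication by the same function of $k$. So (ii) follows from the corresponding property of $U_a^P$.

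(c) \emph{Exchange.} First let $\ba=(a,b)$ and $X=U_{b,a}^{-1}U_{a,b}$. Consider
\begin{align*}
f&=V_a(k_0,k_1)V_b(k_1,k_2)\,e^{-2(s_0k_0^2+s_1k_1^2+s_2k_2^2)},\\
g&=V_b(k_0,k_3)V_a(k_3,k_2)\,e^{-2(s_0'k_0^2+s_3k_3^2+s_2'k_2^2)}.
\end{align*}
By (ii), $U_{a,b}f=Q_{s_2}O_bQ_{s_1}O_ah_{s_0}$ and $U_{b,a}g=Q_{s_2'}O_aQ_{s_3}O_bh_{s_0'}$. Their scalar product is the recipe $(*)$ for two crossing chords. Hence \eqref{four} says that
\begin{equation}\label{gram}
(g,Xf)=\int f\,g\,R_{a,b}\ d\mu^{\otimes4}.
\end{equation}
Varying $s_0,s_1,s_2$ gives $X^*g=\int R_{a,b}\,g\,\mu(dk_3)$. So \eqref{gram} holds for every $f\in L^2$ with bounded support, and varying $s_0',s_3,s_2'$ gives (iii). In particular $X$ commutes with multiplication by bounded functions of $k_0$.

Next let $\ba=(\mathbf c,a,b)$. For fixed values of the variables $p$ of $\mathbf c$, the maps $E_b(E_a\otimes1)$ and $E_a(E_b\otimes1)$ are $U_{a,b}$ and $U_{b,a}$ followed by one and the same substitution, namely $g(y,p,q)\mapsto P^{-a-b}g(Py,p/P,q/P)$. Therefore
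$$U_{\mathbf c,b,a}^{-1}U_{\mathbf c,a,b}=(U_{\mathbf c}\otimes1\otimes1)^{-1}(1\otimes X)(U_{\mathbf c}\otimes1\otimes1).$$
The maps $U_{\mathbf c}$ and $X$ have just one variable $k$ in common, and both act at fixed $k$. The right-hand side is thus $X$ acting on the last three variables. Finally, appending a chord to both lists only tensors $U_{\ba'}^{-1}U_\ba$ with the identity, since the maps $E$ ignore the order. This proves (iii).
\end{proof}

\noindent\textbf{(3.5)} We can now read off the diagram. Choose a point $o$ of the boundary circle between $t_{2N}$ and $t_1$, not aligned with any two vertices (crossings or endpoints). Sweep the disc by the segment joining $o$ to a point which travels once around the circle. This segment meets exactly the chords currently open. List them in the order in which they are met from $o$. They cut the segment into $m+1$ pieces, and we identify $k_0,\dots,k_m$ with the variables of the faces containing these pieces.

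The list changes in three ways:
\begin{itemize}
\item a chord opens at its end, and a face appears;
\item the last chord closes, and a face disappears;
\item two consecutive chords are exchanged at their crossing, where one face disappears and the opposite face appears.
\end{itemize}
The face adjacent to $o$ is present throughout. Every other face, being convex, appears once and disappears once.

In $(*)$, cut each $Q$ into two halves, so that $O_a$ and $O_a^*$ occur only through the bounded operators $Q_sO_a$ and their adjoints. Conjugate at each stage by $U_\ba$, where $\ba$ is the current list. By Lemma 2, an endpoint contributes its factor $V$, a crossing contributes its factor $R$, and an arc of duration $\tau$ bordering $f$ contributes $e^{-2\tau k_f^2}$. Each variable is integrated against $\mu$ once, when its face disappears or in the final scalar product.

To apply (iii) legitimately, insert between all the operators the projections on $\{\max k_j\le L\}$. The resulting expression is the integral in \eqref{main}, restricted to $\{\max_fk_f\le L\}$. The operators are bounded and the projections converge strongly to the identity. So, as $L\to\infty$, this truncated integral tends to $Z$ times the left-hand side of \eqref{main}.

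\medskip\noindent\textbf{(3.6)} It remains to prove absolute convergence. This needs an argument, since $\mu$ grows like $e^{2\pi k}$ and inner faces carry no Gaussian factor.

Consider the sweep from any generic boundary point $o$. At a crossing $x$, let $\sigma_x$ be the sum of the variables of the two faces which appear and disappear there. Let $\sigma_x+\delta_x$ be the sum for the other two faces. The maximum in \eqref{Rb} is then $M_x=\sigma_x+\delta_x^+$. An inner face both appears and disappears at a crossing, so
$$\sum_xM_x-2\sum_{f\ \rm inner}k_f\ \ge\ \sum_x\delta_x^+ .$$
The left-hand side does not depend on $o$. On the other hand, $\delta_x$ changes sign when $o$ passes an endpoint of one of the two chords through $x$. The left-hand side is therefore at least $D=\max_x|\delta_x|$.

Let $K$ and $K'$ be the largest variables of inner and of boundary faces respectively. During a sweep, the variable of a new inner face is a signed sum of $\delta_x$ and three earlier variables. By induction, $K\le C(D+K')$, where $C$ depends only on the diagram. By \eqref{Rb}, the integrand of \eqref{main}, including the densities of $\mu$, is thus bounded by a polynomial times
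\begin{equation}\label{dom}
\exp\Big(-c'K+C'K'-2\sum_f\tau_fk_f^2\Big),\qquad c'>0.
\end{equation}
This is integrable, since $\tau_f>0$ for every boundary face. Theorem 1 is proved. \qed

\section{Proofs of Corollary 1 and Theorems 2 and 3}

\textbf{(4.1)} \emph{Proof of Corollary 1.} Keep $t_1,\dots,t_{2N}$ fixed and let $T$ vary. Formulas \eqref{main} and \eqref{Lb} express the same function of $T$ as a Laplace transform in $2k^2$. The two sides of the corollary therefore agree for almost every $k$. Both are continuous in $k$, by dominated convergence and \eqref{dom}. \qed

\medskip\noindent\textbf{(4.2)} \emph{Proof of Theorem 2.} Put $\kappa=\pi/(2T)$ and $t=2\pi s/T$, so that $0\le t\le C\kappa^{1/4}$. Insert \eqref{R}, with $c=\eta$, into \eqref{otoc}, and write
$$k_j=k_0+\omega_j,\qquad w=u-ik_3,\qquad u'=u+i\delta,\qquad \delta=\omega_2-\omega_1-\omega_3 .$$

(a) \emph{Localization.} Let $k_*=\min k_j$, and take indices modulo $4$. We claim that
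\begin{equation}\label{ineq}
\sum_j(k_j-k_*)\le\sum_j|k_j-k_{j+1}|+|\delta| .
\end{equation}
By symmetry we may assume $k_*=k_0$, and then it suffices to note that $k_2-k_0=(k_2-k_1)+(k_2-k_3)-\delta$.

By Stirling's formula, $|\Pi|$ is at most a polynomial times $e^{-\pi\sum\max(k_j,k_{j+1})}$. With \eqref{intb}, the integrand, including the densities of $\mu$, is bounded by a polynomial in $k$ times $e^{\mathcal E}$, where
$$\mathcal E=\frac\pi2\Big(\sum k_j-\sum|k_j-k_{j+1}|-|\Im u|-|\Im u'|\Big)-2\sum\tau_jk_j^2 .$$
Since $4\tau_j\kappa=\vartheta_j$ and $\sum\vartheta_j=2\pi$, inequality \eqref{ineq} gives
\begin{align}
\mathcal E-2T\kappa^2&\le-\sum\vartheta_j(k_j-k_*)-\frac\pi2\big(|\Im u|+|\Im u'|-|\delta|\big)-2\sum\tau_j(k_j-\kappa)^2\nonumber\\
&\le-c'\Big(\sum|\omega_j|+|\Im u|+\frac{(k_0-\kappa)^2}{\kappa}\Big).\label{dec}
\end{align}
Also $Z\asymp\kappa^{3/2}e^{2T\kappa^2}$. Put $\Lambda=\log^2\kappa$. At a cost smaller than any power of $1/\kappa$, we may restrict the integral to
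$$|\omega_j|\le\Lambda,\qquad|\Im u|\le\Lambda,\qquad|k_0-\kappa|\le\Lambda\sqrt\kappa .$$

(b) \emph{Stirling's approximation.} In this region, six gamma functions have large arguments. They form the three pairs
\begin{gather*}
\Gamma(a+ik_2+ik_3)\,\Gamma(a-ik_0-ik_1),\qquad\Gamma(b+ik_0+ik_3)\,\Gamma(b-ik_1-ik_2),\\
\Gamma(u'+2ik_1)\,\Gamma(u-2ik_3).
\end{gather*}
To each pair apply, with $y=2k_0$ and $\zeta,\zeta'=O(\Lambda)$,
$$\Gamma(\zeta+iy)\Gamma(\zeta'-iy)=2\pi e^{-\pi y}\,y^{\zeta+\zeta'-1}e^{i\pi(\zeta-\zeta')/2}\big(1+O(\Lambda^2/\kappa)\big).$$
With the same relative error, their product with the densities of $\mu(dk_1)\mu(dk_2)\mu(dk_3)$ is
$$(2\pi)^{-3}\,y^{2a+2b+u+u'}\,e^{\pi(\omega_1+\omega_2+\omega_3)/2}.$$
With relative error $O(\Lambda^2\kappa^{-1/4})$, we may replace $y$ here by $2\kappa$, and replace the exponentials in \eqref{otoc} by $\exp(-2Tk_0^2-\sum_{j=1}^3\vartheta_j\omega_j-it\delta)$. The integral in $k_0$ then cancels $Z$, up to a negligible error.

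Take $u'$ as a variable in place of $\omega_2$. We obtain
\begin{multline}\label{lim}
(2\kappa)^{-2a-2b}\mathcal F_T(s)=\int(2\kappa e^t)^u(2\kappa e^{-t})^{u'}\,\Gamma(u)\Gamma(u')\,e^{i(\pi/2-\vartheta_2)(u-u')}\,I\,I'\\
\times\frac{d\omega_1\,d\omega_3}{(2\pi)^2}\,\frac{du\,du'}{(2\pi i)^2}+O(\Lambda^2\kappa^{2\eta-1/4}),
\end{multline}
where the $\omega$'s range over $\R$, $\Re u=\Re u'=\eta$, and
\begin{align*}
I&=\frac{\Gamma(a+i\omega_1)\,\Gamma(a-i\omega_1-u')\,\Gamma(a+i\omega_1+u'-u)}{\Gamma(2a)\,\Gamma(a+i\omega_1+u')}\,e^{(\pi-\vartheta_1-\vartheta_2)\omega_1},\\
I'&=\frac{\Gamma(b-i\omega_3)\,\Gamma(b+i\omega_3-u)\,\Gamma(b-i\omega_3+u-u')}{\Gamma(2b)\,\Gamma(b-i\omega_3+u)}\,e^{(\pi-\vartheta_2-\vartheta_3)\omega_3}.
\end{align*}
Indeed, the product of the first two factors in \eqref{lim} has modulus $(2\kappa)^{2\eta}$. The rest of the integrand does not depend on $\kappa$ or $t$. It decays exponentially in all four variables, by Stirling's formula and \eqref{ineq}, exactly as in \eqref{dec}. This justifies both the error term, which is $O(\kappa^{-\eta})$, and the removal of the cutoffs.

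(c) \emph{Evaluation.} Move the line of $u$ to $\Re u=-2\eta$. The exponential decay persists, as it depends only on imaginary parts. Since $3\eta<b$, the only pole crossed is $u=0$. The new integral is $O((\kappa e^t)^{-2\eta}(\kappa e^{-t})^\eta)=O(\kappa^{-\eta})$.

At $u=0$, the denominators of $I$ and $I'$ which involve the $\omega$'s cancel. The two integrals in $\omega$ are then instances of the inverse Mellin transform of the beta integral,
$$\int\Gamma(\alpha+i\omega)\Gamma(\alpha'-i\omega)\,e^{\varphi\omega}\frac{d\omega}{2\pi}=\frac{\Gamma(\alpha+\alpha')\,e^{i\varphi(\alpha-\alpha')/2}}{(2\cos(\varphi/2))^{\alpha+\alpha'}},\qquad|\varphi|<\pi,$$
valid for $\Re\alpha,\Re\alpha'>0$. The residue is therefore
$$S^{-2a}S'^{-2b}\int_{\Re u'=\eta}\Gamma(u')\,z^{-u'}\,\frac{\Gamma(2a-u')\Gamma(2b-u')}{\Gamma(2a)\Gamma(2b)}\,\frac{du'}{2\pi i}.$$
The quotient equals $\E[(\gamma_{2a}\gamma'_{2b})^{-u'}]$. As $|\arg z|<\pi/2$, Mellin inversion shows that the integral is $\E[\exp(-z\gamma_{2a}\gamma_{2b}')]$. Since $2\kappa=\pi/T$, this is \eqref{chaos}. \qed

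\medskip\noindent\textbf{(4.3)} \emph{Proof of Theorem 3.} At $k=0$ the integrand in \eqref{euler} is positive, so $\mathcal A(0)>0$. The same formula shows that $\mathcal A$ is even in $k_1,k_2,k_3$. It is even in $k_0$ because $\Phi$ is, by Lemma 1, for all $\tau_1,\tau_2,\tau_3$. It is also bounded and holomorphic in a strip, so
$$\Psi(k)=\mathcal A(k)\prod_{j=0}^3\frac{\sinh(2\pi k_j)}{\pi^2k_j}\,e^{-2\tau_jk_j^2}$$
is a Schwartz function on $\R^4$, even in each variable. One integration by parts in each variable gives
$$Z\,\mathcal F_T(s)=\frac1{16\,(4s)^4}\int_{\R^4}\partial_0\partial_1\partial_2\partial_3\big(k_0k_1k_2k_3\Psi\big)\,e^{-2is(k_0^2-k_1^2+k_2^2-k_3^2)}dk .$$
By stationary phase, the integral equals $(\pi/2s)^2(\Psi(0)+O(1/s))$. As $\Psi(0)=(2/\pi)^4\mathcal A(0)$, the theorem follows. \qed

\end{document}
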